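# Continuous symmetry breaking for large quantum spins without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove long-range order, uniformly in the volume, for quantum spin systems with an $O(2)$ symmetry in dimension $d\ge3$. The classical energy is assumed to have a nondegenerate circle of minima, and the spin $S$ and the inverse temperature satisfy $\beta_0\le\beta\le c_0\sqrt S$. The couplings may have any sign. The proof combines a decomposition of the Wick symbol of the Gibbs operator over the subsets of the lattice with local integrations restoring convexity. As an application, Heisenberg antiferromagnets, frustrated or not, are shown to order in every nonzero magnetic field below saturation.

## 1. Statement of results.

Spin-wave theory predicts that a magnet with large spins in dimension $d\geq 3$ breaks a continuous symmetry as soon as its classical ground states do so and are stable. The known proofs of this prediction all use an additional positivity property of the Hamiltonian. Our aim is to remove this restriction when the symmetry group is $O(2)$.

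The infrared bounds of [F-S-S] and [D-L-S] require reflection positivity. For quantum spins, this property is in general destroyed by a uniform magnetic field. It is for this reason that condensation of lattice bosons is obtained in [A-L-S-S-Y] at half filling only. Biskup, Chayes and Starr [B-C-S] transfer phase transitions from classical to quantum spins in the regime $\beta\ll\sqrt S$. They assume that the quantum system is reflection positive, and they treat the transitions accessible to chessboard estimates.

Recently, order was obtained for the nearest-neighbour ferromagnet [O-1] and for the dilute hard-sphere gas [O-2]. In both models the Gibbs operator has a nonnegative kernel. For classical spins, proofs avoiding reflection positivity may be found in [F-S-2], [K-K], [BA] and [G-S]. We know of no earlier result covering general quantum interactions, or frustrated antiferromagnets in a field.

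Fix $d\ge3$ and an integer $\rho\ge1$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $L>4\rho$, be equipped with the sup distance. Set $Q=\{0,\dots,\rho\}^d$ and $Q_x=x+Q$. Each site $y$ carries spin-$S$ operators $\mathbf S_y=(S^1_y,S^2_y,S^3_y)$, written in the usual basis where $S^3_y$ is diagonal and $S_y^1$ is real. We write $\langle A\rangle={\rm Tr}(Ae^{-\beta H})/{\rm Tr}\,e^{-\beta H}$.

**Definition 1.1.** *Let $P$ be a polynomial in noncommuting variables indexed by $Q\times\{1,2,3\}$, and let $h$ be the function that it defines on $(\mathbb S^2)^Q$. Let $|t_0|<1$. We call $P$ admissible if $h$ is real, is invariant under the simultaneous action of $O(2)$ on the first two components of the spins, and satisfies, for some $C_0$:*
$$C_0^{-1}h_*\le h\le C_0h_*,\qquad h_*(\Omega)=\sum_{y\in Q}(\Omega^3_y-t_0)^2+\sum_{y,z\in Q}|\Omega_y-\Omega_z|^2. \tag{1.1}$$
*We denote by $\mathcal H(P,S,L)$ the set of operators*
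$$H=\sum_{x\in\Lambda}H_x,\qquad H_x=P_x\big((\mathbf S_{x+y}/S)_{y\in Q}\big),$$
*where $\deg P_x\le\deg P$, the coefficients of $P_x-P$ are bounded by $S^{-1/2}$, and each $H_x$ is a real symmetric matrix commuting with $\sum_yS^3_y$.*

**Theorem 1.2.** *Let $P$ be admissible and $\varepsilon>0$. There exist $\beta_0,c_0>0$ such that, if $\beta_0\le\beta\le c_0\sqrt S$, then for all $L$, all $H$ in $\mathcal H(P,S,L)$ and all $x\ne y$ in $\Lambda$:*
$$\Big|\frac{\langle S^1_xS^1_y+S^2_xS^2_y\rangle}{S^2}-(1-t_0^2)\Big|\le\varepsilon,\qquad\Big|\frac{\langle S_x^3\rangle}S-t_0\Big|\le\varepsilon. \tag{1.2}$$

The volume thus goes to infinity with $S$ and $\beta$ fixed. In the language of particles, (1.2) is Bose–Einstein condensation of magnons at an arbitrary filling.

We then consider the Heisenberg model. Let $J$ be a real, even, finitely supported function on $\mathbb Z^d\setminus\{0\}$. Set $\widehat J(k)=\sum_z J(z)e^{ik\cdot z}$, $\boldsymbol\pi=(\pi,\dots,\pi)$ and
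$$H=\frac1{2S^2}\sum_{x\in\Lambda}\sum_zJ(z)\,\mathbf S_x\cdot\mathbf S_{x+z}-\frac\mu S\sum_{x\in\Lambda}S^3_x. \tag{1.3}$$

**Theorem 1.3.** *Suppose that $\widehat J$ reaches its minimum only at $\boldsymbol\pi$, with a positive definite Hessian, and that $t_0=\mu/(\widehat J(0)-\widehat J(\boldsymbol\pi))$ satisfies $0<|t_0|<1$. For each $\varepsilon>0$ there exist $\beta_0,c_0,L_0>0$ such that, if $\beta_0\le\beta\le c_0\sqrt S$, if $L\ge L_0$ is even and if $x\neq y$:*
$$\Big|e^{i\boldsymbol\pi\cdot(x-y)}\frac{\langle S^1_xS^1_y+S^2_xS^2_y\rangle}{S^2}-(1-t_0^2)\Big|\le\varepsilon. \tag{1.4}$$

For instance, one may take a coupling $J_1>0$ along the edges and a coupling $0\le J_2<J_1/(2d-2)$ along the diagonals of the plaquettes. When $J_2>0$, no change of the phases of the basis vectors makes the off-diagonal entries of $H$ nonpositive. The two theorems say nothing about small spins, ground states, or the $SU(2)$-invariant case $\mu=0$.

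The starting point of the proof comes from the work of Amour and Nourrigat [A-N] on the Weyl calculus in large dimension. They split the identity in each variable, and obtain a sum over the subsets $E$ of the variables. Each term is a hybrid object, for which a crude bound $K^{|E|}$ is enough because every index in $E$ brings a small factor.

In Section 2 we apply this scheme to the Wick symbol of $e^{-\beta H}$, with hybrid symbols that are quantum in $E$ and classical elsewhere. A second splitting gives a sum of positive terms, each uniformly log-concave outside a set of defects (Section 3). After some estimates on convex actions (Section 4), we group the defects into islands and integrate around each island. This restores uniform convexity in the whole volume (Section 5). A Peierls argument then proves Theorem 1.2 (Section 6), and Theorem 1.3 is deduced in Section 7.

## 2. Wick and hybrid symbols of the Gibbs operator.

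For $\Omega\in(\mathbb S^2)^\Lambda$, let $|\Omega\rangle$ be the normalized product vector satisfying $\Omega_y\cdot\mathbf S_y|\Omega\rangle=S|\Omega\rangle$ for all $y$. Let $\mathbb P$ be the probability measure on $(\mathbb S^2)^\Lambda$ with density proportional to the Wick symbol $\langle\Omega|e^{-\beta H}|\Omega\rangle$. Since $(S+1)\Omega^j_x$ is an anti-Wick symbol of $S_x^j$ (see [LI]), we have for $x\ne y$:
$$\langle S^j_x\rangle=(S+1)\,\mathbb E\,\Omega^j_x,\qquad\langle S^j_xS^j_y\rangle=(S+1)^2\,\mathbb E\,\Omega^j_x\Omega^j_y. \tag{2.1}$$
Let $h_x$ be the translate of $h$ to $Q_x$. For fixed $\Omega$, set $A_x=H_x-h_x(\Omega)$.

**Lemma 2.1.** *There is $K$, depending only on $P$, such that for all $E\subset\Lambda$ and all complex numbers $z_x$ with $|z_x|\le\sqrt S$:*
$$\Big\|\exp\Big(\sum_{x\in E}z_xA_x\Big)|\Omega\rangle\Big\|\le K^{|E|}. \tag{2.2}$$

*Proof.* Set $N_y=S-\Omega_y\cdot\mathbf S_y\ge0$, $N=\sum_yN_y$ and $N(x)=\sum_{y\in Q_x}N_y$. Take at each site a frame whose third vector is $\Omega_y$. The components of $\mathbf S_y/S-\Omega_y$ are combinations, with bounded coefficients, of $N_y/S$ and of the two ladder operators divided by $S$.

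Each of these three operators $M$ satisfies $\|M\|\le2$ and $\|M\psi\|\le(2/S)^{1/2}\|(N_y+1)^{1/2}\psi\|$. Conjugation by $e^{\lambda N}$ multiplies $M$ by $1$ or $e^{\pm\lambda}$. Now $A_x$ is a polynomial in these operators, with bounded degree and coefficients, and its constant term is $O(S^{-1/2})$. Hence:
$$\|e^{\lambda N}A_xe^{-\lambda N}\psi\|\le CS^{-1/2}\|(N(x)+1)^{1/2}\psi\|,\qquad0\le\lambda\le1.$$
Set $\psi(s)=e^{(1-s)N}\exp(s\sum_{x\in E} z_xA_x)|\Omega\rangle$, so that $\psi(0)=|\Omega\rangle$. Since $\sum_xN(x)=|Q|N$, we get:
$$\frac12\frac d{ds}\|\psi\|^2\le-\langle\psi,N\psi\rangle+C\sum_{x\in E}\|\psi\|\,\|(N(x)+1)^{1/2}\psi\|\le C'|E|\,\|\psi\|^2.$$
Integrating up to $s=1$ gives (2.2). □

A nonempty set $Y\subset\Lambda$ is called connected if it is connected for the relation $Q_x\cap Q_{x'}\neq\emptyset$. The *cubes of* $Y$ are the $Q_x$ with $x\in Y$.

**Proposition 2.2.** *For each $\delta\in(0,1)$ there is $c_0>0$ such that, if $0<\beta\le c_0\sqrt S$, the density of $\mathbb P$ is proportional to*
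$$e^{-\beta\sum_xh_x}\prod_{Y\ {\rm connected}}(1+f_Y),\qquad\text{with}\quad \sup_x\sum_{Y\ni x}\delta^{-|Y|}\|f_Y\|_\infty\le1. \tag{2.3}$$
*Each $f_Y$ is nonnegative, $O(2)$-invariant, and depends only on the spins in the cubes of $Y$.*

*Proof.* Define the hybrid symbols and their alternating sums by:
$$\Phi_E=\langle\Omega|e^{-\beta\sum_{x\in E}A_x}|\Omega\rangle,\qquad\Gamma_E=\sum_{I\subset E}(-1)^{|E\setminus I|}\Phi_I.$$
The Wick symbol of $e^{-\beta H}$ is $e^{-\beta\sum h_x}\Phi_\Lambda$, and $\Phi_\Lambda=\sum_{E\subset\Lambda}\Gamma_E$. These real functions are invariant under rotations about the third axis. They are also invariant under $\Omega^2\mapsto-\Omega^2$, because complex conjugation implements this reflection on the coherent states.

Since $|\Omega\rangle$ is a product vector, $\Gamma_E$ is multiplicative over the connected components of $E$. Moreover, $\Gamma_E$ is the integral over $[0,1]^E$ of the derivative $\prod_{x\in E}\partial_{s_x}$ of $\langle\Omega|e^{-\beta\sum_E s_xA_x}|\Omega\rangle$. If $2\beta\le\sqrt S$, Lemma 2.1 and Cauchy's inequalities yield:
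$$|\Gamma_E|\le(2K\beta/\sqrt S)^{|E|}.$$

At most $C^n$ connected sets of cardinality $n$ contain a given site. For any $\lambda>0$ and for $c_0$ small enough, we therefore have, for all connected $Y$:
$$\sum_{Y':\ Y',\ Y\cup Y'\ {\rm connected}}|\Gamma_{Y'}|e^{(1+\lambda)|Y'|}\le|Y|.$$
Under this condition, the theorem of Kotecký and Preiss [K-P] gives $\log\Phi_\Lambda=\sum_YW_Y$ with $|W_Y|\le e^{-\lambda|Y|}$. Here $W_Y$ collects the clusters whose union is the connected set $Y$, and it is a real function of the $\Gamma_{Y'}$, $Y'\subset Y$. We take $\lambda$ large and $f_Y=\exp(W_Y+e^{-\lambda|Y|})-1$. □

## 3. Decomposition formula.

A *field* is a pair $\xi=(u,\eta)$, where $u$ is a real function on $\Lambda$ and $\eta$ is a real 1-form on its edges. Let $\|\xi\|_x^2$ be the sum of the squares of $u$ and $\eta$ over the sites and edges of $Q_x$. Set:
$$\|\xi\|_X^2=\sum_{x\in X}\|\xi\|^2_x,\qquad\|\xi\|=\|\xi\|_\Lambda,\qquad\iota(u,\eta)=(u,-\eta).$$
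The lattice exterior derivative is denoted by ${\rm d}$. For a pair of functions $f=(u,\phi)$, set $\nabla f=(u,{\rm d}\phi)$. We use three sets of fields:

- $\mathcal G$ is the space of all $\nabla f$.
- $\mathcal L$ is the group of all $(u,{\rm d}\phi+pn)$, where $p=2\pi\sqrt\beta$ and $n$ is an integer 1-form. Each coset of $\mathcal G$ in $\mathcal L$ carries the Lebesgue measure of $\mathcal G$.
- $\mathcal K(D)$, for $D\subset\Lambda$, is the space of fields that are *closed* (${\rm d}\eta=0$) on all the cubes of $\Lambda\setminus D$.

Write $\Omega_y=(\sqrt{1-t_y^2}\,e^{i\theta_y},t_y)$, so that the surface measure is $dt_y\,d\theta_y$. A field $\xi\in\mathcal L$ determines $\Omega$, up to a global rotation, by:
$$t_y\equiv t_0+u_y/\sqrt\beta\ \ ({\rm mod}\ 2),\quad t_y\in[-1,1),\qquad{\rm d}\theta\equiv\eta/\sqrt\beta\ \ ({\rm mod}\ 2\pi). \tag{3.1}$$
For $m:\Lambda\to\{0,1,2,\dots\}$, the *mass* of a set $X$ is $m(X)=\sum_{x\in X}m(x)$.

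**Proposition 3.1.** *There are constants $0<a<b$, depending only on $h$, with the following property. For each $T\ge1$ there are $\beta_0,c_0$ such that, if $\beta_0\le\beta\le c_0\sqrt S$, the law of $\Omega$ modulo rotations is the image under (3.1) of the probability measure on pairs $(m,\xi)$, $\xi\in\mathcal L$, proportional to*
$$\mathbf 1_{\mathcal K(D)}(\xi)\,w_m(\xi)\exp\Big(-\frac a2\|\xi\|_D^2-\sum_{x\notin D}U_x(\xi)\Big)d\xi,\qquad D={\rm supp}\,m. \tag{3.2}$$
*The functions $U_x$ and $w_m$ are $\iota$-invariant and satisfy:*

*(i) $U_x$ is smooth on the space of all fields, $U_x(0)=0$, $U'_x(0)=0$, and $a\|v\|_x^2\le U_x''(\xi)[v,v]\le b\|v\|_x^2$.*

*(ii) $w_m$ depends only on $\xi$ in the cubes of $D$, it vanishes unless $\|\xi\|_D^2\le Tm(D)$, and $0\le w_m\le e^{-aTm(D)}$.*

*(iii) $w_{m+m'}=w_mw_{m'}$ if the supports of $m$ and $m'$ are at distance $>\rho$.*

*Proof.* We first unfold the measure. Attach to each coordinate of $\xi/\sqrt\beta$ an interval $J$, equal to $[-1-t_0,1-t_0)$ for a site and to $[-\pi,\pi)$ for an edge. Set $\chi(s)=e^{-\beta s^2}$ outside $J$, and define $\chi$ on $J$ by $\sum_{n\in\mathbb Z}\chi(s+n|J|)=1$. Then $\chi\to1$ uniformly on $J$ as $\beta\to\infty$. The product of the $\chi$ over all coordinates has sum $1$ on each fibre of (3.1). We may thus replace $\mathbb P$ by the measure on $\mathcal L$ whose density is (2.3) multiplied by this product.

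Share each factor $\chi$ equally among the cubes containing the corresponding site or edge. The density becomes $\prod_xF_x\prod_Y(1+f_Y)$. Denoting by $\omega$ the restriction of $\xi/\sqrt\beta$ to $Q_x$, we have:
$$(1-\delta_1)e^{-\beta G(\omega)}\le F_x\le e^{-\beta G(\omega)},\qquad G(\omega)=h_x+\sum_j\frac{\omega_j^2}{n_j}\mathbf 1_{\omega_j\notin J_j}.$$
Here $n_j$ is the number of cubes sharing the coordinate $j$, and $\delta_1\to0$ as $\beta\to\infty$. By (1.1) and compactness, $c|\omega|^2\le G(\omega)\le C|\omega|^2$.

Next, we construct a convex majorant of $G$. Small values of $\omega$ are closed, since their curl is a multiple of $2\pi$. Near $0$, $G$ is therefore a smooth function on the subspace of closed $\omega$, with a positive definite Hessian. Extend it near $0$ by composing with the orthogonal projection on this subspace and adding the squared distance to it. Keep its quadratic Taylor polynomial, and multiply the remainder by a radial cutoff at scale $\kappa$, equal to $1$ for $|\omega|\le\kappa$. For small $\kappa$ the result is uniformly convex. Finally, add a smooth convex radial function with bounded Hessian, vanishing for $|\omega|\le\kappa/2$ and larger than $C|\omega|^2$ for $|\omega|\ge\kappa$.

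We obtain an $\iota$-invariant function $g\ge G$, equal to $G$ for $|\omega|\le\kappa/2$. Choose $a,b$ so that $a\le g''\le b$ and $G\ge3a|\omega|^2$. Then $U_x=\beta g(\omega)$ satisfies (i).

Let $\mathbf 1_x$ indicate that $\xi$ is closed on $Q_x$, and write:
$$(1-\delta_1)^{-1}F_x=\mathbf 1_xe^{-U_x}+r_x. \tag{3.3}$$
Both terms are nonnegative, and the first is at most $e^{-2a\|\xi\|_x^2}$. We have $r_x\le2\delta_1e^{-\beta G}$ if $|\omega|\le\kappa/2$, and $r_x\le2e^{-\beta G}$ otherwise. Fix $\delta=e^{-aT}/2e$. For $\beta_0$ large, both cases give $r_x\le\delta e^{-2a\|\xi\|_x^2}$. We take $c_0$ from Proposition 2.2 for this $\delta$.

Now expand the product of the expressions (3.3) and of the $1+f_Y$. A term is indexed by the set $E$ where $r_x$ is selected and by a family $\mathcal Y$ of connected sets. Collect the terms according to $D=E\cup\bigcup_{Y\in\mathcal Y}Y$. By (2.3), the coefficient of $\prod_{x\notin D}\mathbf 1_xe^{-U_x}$ is at most
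$$e^{-2a\|\xi\|_D^2}\,\delta^{|D|}\,2^{|D|}\prod_{Y\subset D}(1+\delta^{-|Y|}f_Y)\le e^{-aT|D|-2a\|\xi\|_D^2}.$$
Define $w_m$ as this coefficient multiplied by $e^{a\|\xi\|_D^2/2}$ and by the indicator that $m(x)=1+\lfloor\|\xi\|_x^2/T\rfloor$ for all $x\in D$.

A rotation-invariant function of the spins in the cubes of a connected set depends only on $\xi$ in these cubes, and $\iota$ corresponds to $\theta\mapsto-\theta$. Properties (ii), (iii) and the invariance follow. □

## 4. Estimates for convex actions.

In Sections 4 to 6, $C$ and $c$ denote positive constants depending only on $d$ and $h$. In particular, they do not depend on $T$, $\beta$ or $L$.

We use two results proved in [B-L]. The first is Prékopa's theorem: marginals of log-concave functions are log-concave. The second is the Brascamp–Lieb inequality: if $U''\ge M>0$, the variance of a linear form $l$ for the density proportional to $e^{-U}$ is at most $l\cdot M^{-1}l$.

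A *cell* is a set $X\subset\Lambda$ together with an $\iota$-invariant $C^2$ function $U_X$ on some space $\mathcal K(D)$, such that:
$$\frac a2\|v\|_X^2\le U_X''(\xi)[v,v]\le2b\|v\|_X^2,\qquad|U'_X(0)[v]|\le\gamma_X\|v\|_X,\qquad\gamma_X\le|X|. \tag{4.1}$$
Cells considered together have the same domain $\mathcal K(D)$. Note that (4.1) implies:
$$|U_X'(\xi)[v]|\le(\gamma_X+2b\|\xi\|_X)\|v\|_X. \tag{4.2}$$
In particular, $U_X$ depends only on $\xi$ in the cubes of $X$.

**Lemma 4.1.** *Let $\Lambda$ be partitioned into cells. Set $U=\sum U_X$ and $Z=\int_{\mathcal G}e^{-U}$, and let $\mathbb E_{\mathcal G}$ be the corresponding expectation on the fields $\xi=(u,{\rm d}\phi)$.*

*(i) For all $x,y$, we have $\mathbb E_{\mathcal G}(\phi_x-\phi_y)^2\le C$.*

*(ii) There is a constant $\epsilon_0>0$ such that, if ${\rm diam}\,X\le\epsilon_0\,{\rm dist}(x,X)$ for all the cells, then $\mathbb E_{\mathcal G}\|\xi\|_x^2\le C$.*

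*(iii) If $\beta\geq1$ and $q$ is an integer 2-form, the integral of $e^{-U}$ over $\{\xi\in\mathcal L\cap\mathcal K(D):{\rm d}\eta=pq\}$ is at most $(1+Ce^{-c\beta})Z$.*

*Proof.* (i) The mean of $\phi_x-\phi_y$ vanishes by $\iota$-invariance. Its variance is at most $2/a$ times the effective resistance between $x$ and $y$. This resistance is bounded uniformly in $L$, since $d\ge3$.

(ii) Set $\psi(y)=(\epsilon_0^{-1}+|y-x|)^{-2d-1}$. On the cubes of a cell $X$, we have $\psi=\psi_X(1+O(\epsilon_0))$ for some constant $\psi_X$. By convexity in $u$ and by (4.2):
$$U_X'(\xi)[(\psi u,0)]\ge\psi_X\Big(\frac a2\|u\|_X^2-(\gamma_X+2b\|\eta\|_X)\|u\|_X-C\epsilon_0(\gamma_X+2b\|\xi\|_X)\|u\|_X\Big).$$
An integration by parts gives $\mathbb E_{\mathcal G}U'(\xi)[(\psi u,0)]=\sum_y\psi(y)$, and (i) gives $\mathbb E_{\mathcal G}\|\eta\|_X^2\le C|X|$. For $\epsilon_0$ small, we deduce:
$$\sum_X\psi_X\mathbb E_{\mathcal G}\|u\|_X^2\le C\sum_X\psi_X|X|^2\le C\sum_y\psi(y)(1+|y-x|)^d\le C.$$
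Together with (i), this proves (ii).

(iii) Set $Z(\xi)=\int_{\xi+\mathcal G}e^{-U}$. The function $-\log Z(\xi)-\frac a4{\rm dist}(\xi,\mathcal G)^2$ is convex by Prékopa's theorem. It is even, because $\xi+\iota\xi\in\mathcal G$. Thus:
$$Z(\xi)\le Z\exp\Big(-\frac a4{\rm dist}(\xi,\mathcal G)^2\Big)\le Z\exp\Big(-\frac a4L^d|\bar\eta|^2\Big),$$
where $\bar\eta\in\mathbb R^d$ is the vector of the averages of $\eta$ in the $d$ directions.

Two cosets with the same $q$ differ by their winding numbers. Hence $\bar\eta$ maps these cosets injectively into a translate of $(p/L)\mathbb Z^d$. By Poisson summation, the Gaussian sum over such a translate is at most $\sum_{j\in\mathbb Z^d}e^{-ap^2L^{d-2}|j|^2/4}\le1+Ce^{-c\beta}$. □

The next lemma is local. Let $B_t$ be the box of radius $t$ around a fixed site, and suppose $\rho<r$ and $16r\le\ell\le L/10$. Let $X\supset B_{2\ell}$ be a disjoint union of cells of diameter at most $r$, and let $U$ be the sum of their functions. Given $I\subset B_r$, set:
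$$V=\{\nabla f:\ {\rm supp}\,f\subset B_\ell\},\qquad V_0=\{\zeta\in V:\ \|\zeta\|_I=0\}. \tag{4.3}$$
Let $\mathbb E_\xi$ be the expectation on $\xi+V_0$ with density proportional to $e^{-U}$.

**Lemma 4.2.** *There is $\alpha\in(0,1]$, depending only on $d,\rho,a,b$, such that the following holds with $\sigma=(r/\ell)^\alpha$. Let $\xi,v\in\mathcal K(D)$, with $v$ closed in $B_{2\ell}$.*

*(i) If $v$ is orthogonal to $V$, then $\|v\|_{B_{4r}}\le C\sigma\|v\|_X$.*

*(ii) If $\|v\|_I=0$ and if $g$ is 1-Lipschitz for the seminorm $\|\cdot\|_{B_{4r}}$, then $|\mathbb E_{\xi+v}\,g-\mathbb E_\xi\, g|\le C\sigma\|v\|_X$.*

*Proof.* We begin with (ii), combining the coupling of [FU-SP] with the hole-filling argument of [W]. Write $V_0=\nabla\mathcal F$, where $\mathcal F$ is a space of pairs of functions supported in $B_\ell$, equipped with the $\ell^2$ scalar product. Let $f^1,f^2$ be the Langevin diffusions on $\mathcal F$ for the potentials $U(\xi+\nabla\cdot)$ and $U(\xi+v+\nabla\cdot)$, driven by the same Brownian motion. Starting each of them at equilibrium and taking a limit of time averages, we may assume that the pair is stationary.

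Set $\Delta=v+\nabla(f^2-f^1)$. Since $v$ is closed, we have $\Delta=\nabla f$ in $B_{2\ell}$, where $f-(f^2-f^1)$ does not depend on time. The noises cancel, so that:
$$(\dot f,\psi)=-\mathbf a[\Delta,\nabla\psi],\qquad\psi\in\mathcal F. \tag{4.4}$$
The random bilinear form $\mathbf a$ is an average of $U''$ along a segment. It is therefore a sum over the cells of forms obeying the Hessian bounds (4.1).

Take first $\psi=f^2-f^1$. Stationarity gives $\mathbb E\,\mathbf a[\Delta,\Delta-v]=0$, hence $\mathbb E\|\Delta\|_X^2\le C\|v\|_X^2$.

Let now $4r\le t\le\ell/4$. Let $0\le\chi\le1$ be $1/t$-Lipschitz, equal to $1$ on $B_{2t}$ and to $0$ outside $B_{3t}$. For $f=(u,\phi)$, set $\bar f=(0,\sum\chi\phi/\sum\chi)$ and $\psi=\chi(f-\bar f)$. On the cubes of $I$ we have $\nabla\psi=\Delta=0$, so $\psi\in\mathcal F$. The left side of (4.4) is the time derivative of $\frac12\sum\chi|f-\bar f|^2$. Therefore:
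$$\mathbb E\,\mathbf a[\Delta,\nabla\psi]=0. \tag{4.5}$$

We have $\nabla\psi=\Delta$ on the cubes of the cells meeting $B_t$, and $\nabla\psi=0$ on the cubes of the cells not contained in $B_{4t}$. The Poincaré inequality in $B_{4t}$ gives $\|\nabla\psi\|\le C\|\Delta\|_{B_{4t}}$. With $e(t)=\mathbb E\|\Delta\|^2_{B_t}$, (4.5) then implies:
$$e(t)\le C\big(e(4t)-e(t)\big)^{1/2}e(4t)^{1/2}.$$
It follows that $e(t)\le4^{-2\alpha}e(4t)$ for some $\alpha\in(0,1]$. By iteration, $e(4r)\le C\sigma^2\|v\|_X^2$, and this proves (ii).

For (i), take $\Delta=v$, and take for $\mathbf a$ the scalar product associated with $a\|\cdot\|_X^2$. Then (4.5) holds by orthogonality, and the same iteration applies. □

## 5. Integration around the defects.

From now on, $T$ is larger than a constant depending only on $d$ and $h$. Set:
$$R_k=T^{2(k+2)^2/\alpha}\quad(k\ge-1),\qquad r_k=T^{k+1}R_{k-1},\qquad\ell_k=R_k/T\quad(k\ge0).$$
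These scales satisfy:
$$(r_k/\ell_k)^\alpha\le T^{-2(k+1)}. \tag{5.1}$$

An $R$-component of a set is a connected component for the relation $|x-y|\le R$. Given $m$, set $D_0={\rm supp}\,m$. The *islands of level $k$* are the $R_k$-components of $D_k$ with mass $<2^{k+1}$, and $D_{k+1}$ is the union of the other components. The islands form a partition of $D_0$. This grouping, and the counting below, are in the spirit of [F-S-1].

**Lemma 5.1.** *An island of level $k$ has mass in $[2^k,2^{k+1})$ and diameter at most $2^{k+1}R_{k-1}$. Its distance to any other island of level $\ge k$ exceeds $R_k$. At most $T^{C2^k}$ functions occur as the restriction of some $m$ to an island of level $k$ containing a given site.*

*Proof.* An island of level $0$ is a single site of mass $1$. For $0\le j<k$, an island of level $k$ is a union of $R_j$-components of $D_j$, each of mass at least $2^{j+1}$. There are thus fewer than $2^{k-j}$ of them, and only one when $j=k-1$. This gives the bounds on the mass and on the diameter. The separation follows from the definition.

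Joining the components scale after scale, we obtain a spanning tree with fewer than $2^{k-j}$ edges longer than $R_j$. The product of the lengths of its edges is at most
$$M=\prod_{0\le j<k}R_j^{2^{k+1-j}}\le T^{C2^k}.$$
There are at most $4^n$ rooted plane trees with $n$ vertices. The root being fixed, each has at most $M^{d+1}(\sum_{z\ne0}|z|^{-d-1})^{n-1}$ embeddings obeying this bound. Finally, $n<2^{k+1}$, and there are at most $2^{2^{k+1}}$ choices for the values of $m$. □

An island $I$ of level $k$ *covers* the sites at distance at most $R_k$ from it. It is *small* if $R_k<L$. It is *free* if none of its sites is covered by another island. An island that is not small covers all of $\Lambda$. Consequently, if one island is free, all the others are small. We choose a site $x_I$ in each island, and write $w_I$ for $w_{m\mathbf 1_I}$.

The idea of gaining convexity by a partial integration appears in [C-D-M]. Here the integration is performed only near the islands, on a scale adapted to each of them.

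**Proposition 5.2.** *Let $m$ have positive probability and set $D={\rm supp}\,m$. Let $I_0$ be either a free island or the empty set, and suppose that the other islands, forming a family $\mathcal I$, are small. Then $\Lambda\setminus I_0$ has a partition into cells with domain $\mathcal K(I_0)$ such that:*

*(i) Each cell is a single site, or is contained in $B(x_I,3\ell_k)$ for some $I\in\mathcal I$ of level $k$.*

*(ii) Let $\Phi\ge0$ be a function on $\mathcal L$, invariant under the addition of $(u,{\rm d}\phi+pn)$ whenever $u,\phi,n$ are supported in a box $B(x_I,\ell_k)$, with $I\in\mathcal I$ of level $k$. Then:*
$$\int_{\mathcal L\cap\mathcal K(D)}\Phi\;e^{-\frac a2\|\xi\|^2_{D\setminus I_0}-\sum_{x\notin D}U_x}\prod_{I\in\mathcal I}w_I\;d\xi=\int_{\mathcal L\cap\mathcal K(I_0)}\Phi\;e^{-\sum_XU_X}\,d\xi. \tag{5.2}$$

*Proof.* We start from the partition into single sites, with the functions $U_x$ or $\frac a2\|\xi\|_x^2$. The islands of $\mathcal I$ are removed one at a time, in order of increasing level. Removing an island $I$ of level $k$ will merge some cells into a cell $X\subset B(x_I,3\ell_k)$, said to be of level $k$, which satisfies:
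$$(a-\tau_k)\|v\|_X^2\le U_X''[v,v]\le(b+\tau_k)\|v\|_X^2,\qquad\gamma_X^2\le C_1^{k+1}|X|. \tag{5.3}$$
Here $\tau_k=\sum_{j=0}^kT^{-j-1}$, $\tau_{-1}=0$, and $C_1$ is fixed in Step 4. Since we shall have $|X|\ge\ell_k\ge T^{2k+2}$, (5.3) implies (4.1) for large $T$.

Let $I$, of level $k$, be the next island, and let $D^*$ be the union of the islands not yet removed, including $I$ and $I_0$. We use the setting of Lemma 4.2 with centre $x_I$, $r=r_k$ and $\ell=\ell_k$. The box $B_{3\ell}$ meets neither $D^*\setminus I$ nor a cell of level $k$. Let $X$ be the union of the cells meeting $B_{2\ell}$. Their diameters are at most $r$, so that $B_{2\ell}\subset X\subset B_{3\ell}$. Let $U$ be the sum of their functions, and set $\mathcal K'=\mathcal K(D^*\setminus I)$.

*Step 1. Vortices and extension.* Let $q$ be a closed integer 2-form vanishing on the cubes of $\Lambda\setminus I$. Each connected piece of $q$ has diameter at most $C|I|$, and is dual to a cycle of dimension $d-2\ge1$. We push this cycle to a corner of its bounding box, one direction after the other. This gives an integer 1-form $n_q$, supported within distance $C|I|$ of $I$, such that
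$${\rm d}n_q=q,\qquad\|n_q\|_{\ell^1}\le C|I|\,\|q\|_{\ell^1}$$
(compare [F-S-2]). We may choose $n_{-q}=-n_q$. The set $\mathcal L\cap\mathcal K(D^*)$ is the disjoint union of the translates of $\mathcal L\cap\mathcal K'$ by the fields $(0,pn_q)$.

A field $v\in\mathcal K'$ has the form $(u,{\rm d}\phi)$ in $B_{2\ell}$. On each component of the graph formed by the cubes of $I$, normalize $\phi$ to vanish at a fixed site. Then extend $u$ and $\phi$ by zero. This defines a linear map $\mathsf E:\mathcal K'\to V$ such that:
$$\|v-\mathsf Ev\|_I=0,\qquad\|\mathsf Ev\|\le C|I|\,\|v\|_I. \tag{5.4}$$
Its restriction to $V$ is a projection, and $V=V_0\oplus\mathsf EV$.

Let $\Pi$ be the orthogonal projection on $V$. Set $v^\perp=v-\Pi v$ and $\Theta v=v^\perp-\mathsf Ev^\perp$. Then $\Theta v\in v+V$ and $\|\Theta v\|_I=0$. By (5.4) and Lemma 4.2 (i):
$$\|v\|_X^2=\|v^\perp\|_X^2+\|\Pi v\|^2,\qquad\|\Theta v\|_X^2\le(1+C4^k\sigma^2)\|v^\perp\|_X^2. \tag{5.5}$$

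*Step 2. The new cell.* Consider the fields $z=(0,pn_q)+\zeta_1$ with $\zeta_1\in\mathsf EV$, and the measure $\nu=\sum_qw_I(z)\,d\zeta_1$ on them. It is nonzero because $m$ has positive probability. On its support we have $\|z\|_I^2\le T2^{k+1}$. This gives successively:
$$p\|q\|_{\ell^1}\le C2^k\sqrt T,\qquad \|pn_q\|\le C4^k\sqrt T,\qquad\|z\|\le s:=C8^k\sqrt T. \tag{5.6}$$
The last bound uses (5.4) and $\zeta_1=\mathsf E\zeta_1$. We also have $\|z\|_{\Lambda\setminus B_r}=0$.

For $\xi\in\mathcal K'$, define:
$$e^{-W_z(\xi)}=\int_{V_0}e^{-U(\Theta\xi+z+\zeta)}d\zeta,\qquad e^{-W(\xi)}=\int e^{-W_z(\xi)}\nu(dz),\qquad U_X=W+\frac a2\|\Pi\xi\|^2+{\rm const}.$$
The function $W$ is invariant under $V$ and under $\iota$. For $\xi\in\mathcal L\cap\mathcal K'$ and $\zeta\in V_0$, we have $w_I(\Theta\xi+z+\zeta)=w_I(z)$. With the appropriate constant, we get for these $\xi$:
$$\sum_q\int_V(w_Ie^{-U})\big(\xi+(0,pn_q)+\zeta\big)\,d\zeta=\int_Ve^{-U_X(\xi+\zeta)}d\zeta.$$
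All the other factors in the integral, including $\Phi$, are invariant under $V$ and under the $(0,pn_q)$. By Fubini's theorem, we may replace $w_Ie^{-U}$ by $e^{-U_X}$ and $\mathcal K(D^*)$ by $\mathcal K'$. It remains to check (5.3).

*Step 3. The Hessian.* We first have:
$$(a-\tau_{k-1})\|v^\perp\|_X^2\le W_z''[v,v]\le(b+\tau_{k-1})\|\Theta v\|_X^2. \tag{5.7}$$
The lower bound follows from Prékopa's theorem, since $\|\Theta v+\zeta\|_X\ge\|v^\perp\|_X$ for all $\zeta\in V_0$. For the upper bound, $W_z''[v,v]$ is the mean of $U''[\Theta v,\Theta v]$ minus a variance.

Let $z$ and $z+z_1$ belong to the support of $\nu$. Then:
$$\frac d{dt}W_{z+tz_1}(\xi)=\mathbb E_{\Theta\xi+z+tz_1}\,U'(\cdot)[z_1].$$
The function $U'(\cdot)[z_1]$ involves only the cells meeting $B_r$. It is therefore $4bs$-Lipschitz for $\|\cdot\|_{B_{4r}}$. We apply Lemma 4.2 (ii) to multiples of $\Theta v$ and integrate in $t$. This yields:
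$$|W'_{z+z_1}(\xi)[v]-W'_z(\xi)[v]|\le Cs\sigma\|v^\perp\|_X. \tag{5.8}$$

For the probability measure proportional to $e^{-W_z(\xi)}\nu(dz)$, the quantity $W''[v,v]$ is the mean of $W_z''[v,v]$ minus the variance of $W_z'[v]$. From (5.5), (5.7) and (5.8):
$$(a-\tau_{k-1}-Cs^2\sigma^2)\|v^\perp\|_X^2\le W''[v,v]\le(b+\tau_{k-1}+Cs^2\sigma^2)\|v^\perp\|_X^2.$$
By (5.1) and (5.6), $Cs^2\sigma^2\le T^{-k-1}$ for large $T$. Adding $a\|\Pi v\|^2$ gives the first part of (5.3).

*Step 4. The gradient at the origin.* Let $\gamma^2$ be the sum of the $\gamma_{X'}^2$ over the merged cells $X'$. Write the points of $z+V_0$ as $z+\zeta$. An integration by parts gives:
$$\mathbb E_z\,U'(z+\zeta)[\zeta]=\dim V_0\le2|X|.$$
Using convexity, (4.2) and $s^2\le|X|$, we obtain $\mathbb E_z\|\zeta\|^2\le C(\gamma^2+|X|)$.

Now $U_X'(0)[v]$ is an average over $z$ of $\mathbb E_z\,U'(z+\zeta)[\Theta v]$. By (4.2) and (5.5), we may thus take $\gamma_X^2\le C_2(\gamma^2+|X|)$, where $C_2\ge1$ depends only on $d$ and $h$. By induction, $\gamma^2\le C_1^k|X|$. The second part of (5.3) follows with $C_1=2C_2$. □

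## 6. Proof of Theorem 1.2.

We apply Proposition 3.1, taking moreover $\beta_0\ge T$. The probability measure on the pairs $(m,\xi)$ is still denoted by $\mathbb P$, and $Z(m)$ is the integral of (3.2) over $\mathcal L$.

**Lemma 6.1.** *If $I_0$ is a free island of $m$ and $m'=m\mathbf 1_{\Lambda\setminus I_0}$, then:*
$$Z(m)\le e^{-(aT-C)m(I_0)}Z(m'). \tag{6.1}$$

*Proof.* We may suppose $Z(m)>0$. Take the cells given by Proposition 5.2, and add to them the sites of $I_0$ with the functions $\frac a2\|\xi\|_x^2$. Let $Z$ and $\mathbb E_{\mathcal G}$ be as in Lemma 4.1 for this partition of $\Lambda$.

For $\Phi=w_{I_0}e^{-a\|\xi\|^2_{I_0}/2}$, the left side of (5.2) is $Z(m)$. On the right side, $q={\rm d}\eta/p$ is an integer form carried by at most $C|I_0|$ plaquettes. Where $\Phi\neq0$, it satisfies:
$$\|q\|_{\ell^1}\le\|q\|^2_{\ell^2}\le CTm(I_0)/p^2\le Cm(I_0).$$
There are at most $e^{Cm(I_0)}$ such forms. Lemma 4.1 (iii) then gives $Z(m)\le e^{-(aT-C)m(I_0)}Z$.

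For $\Phi=\prod_{x\in I_0}\mathbf 1_xe^{-U_x}$, the left side of (5.2) is $Z(m')$. Restricting the right side to $\mathcal G$ and using Jensen's inequality, we get:
$$Z(m')\ge Z\exp\Big(-\frac b2\sum_{x\in I_0}\mathbb E_{\mathcal G}\|\xi\|_x^2\Big).$$
A site $x\in I_0$ is covered by no other island. A cell contained in $B(x_I,3\ell_k)$ thus has diameter at most $6R_k/T$ and lies at distance at least $R_k/2$ from $x$. For $T\ge12/\epsilon_0$, Lemma 4.1 (ii) applies and gives $Z(m')\ge Ze^{-C|I_0|}$. □

**Proposition 6.2.** *For large $T$, the probability that a given site is covered by some island is at most $e^{-aT/2}$.*

*Proof.* Suppose that $x$ is covered by an island. If this island is not free, one of its sites is covered by another island, whose level is strictly higher by Lemma 5.1. Repeating this, we reach a free island, of level $k$ say. Its distance to $x$ is at most $\sum_{j\le k}(R_j+2^{j+1}R_{j-1})\le2R_k$.

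By Lemma 5.1, there are at most $(5R_k)^dT^{C2^k}\le T^{C'2^k}$ possibilities for the restriction of $m$ to this island. When this restriction is fixed, the map $m\mapsto m'$ of Lemma 6.1 is injective. The probability is therefore at most
$$\sum_{k\ge0}T^{C'2^k}e^{-(aT-C)2^k}\le e^{-aT/2}.\qquad\square$$

*End of the proof of Theorem 1.2.* Consider the bounded rotation-invariant function:
$$\Psi=(\Omega_x^3-t_0)^2+(\Omega_y^3-t_0)^2+|\Omega_x-\Omega_y|^2.$$
Fix $m$ of positive probability such that neither $x$ nor $y$ is covered. All the islands are then small. Proposition 5.2 applies with $I_0=\emptyset$, both to $\Phi=1$ and to $\Phi=\Psi$. Hence $\mathbb E(\Psi\mid m)$ is the mean of $\Psi$ for the weight $e^{-\sum U_X}$ on $\mathcal L\cap\mathcal K(\emptyset)$.

By Lemma 4.1 (iii) with $q=0$, the complement of $\mathcal G$ has relative weight at most $Ce^{-c\beta}$. On $\mathcal G$, (3.1) gives:
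$$\Psi\le\frac C\beta\big(u_x^2+u_y^2+(\phi_x-\phi_y)^2\big).$$
As in Lemma 6.1, the hypothesis of Lemma 4.1 (ii) holds at $x$ and at $y$. Thus $\mathbb E(\Psi\mid m)\le C/\beta$. With Proposition 6.2, we obtain:
$$\mathbb E\,\Psi\le C(\beta^{-1}+e^{-aT/2}). \tag{6.2}$$

Finally, we have:
$$\Omega_x^1\Omega_y^1+\Omega_x^2\Omega_y^2=1-\tfrac12|\Omega_x-\Omega_y|^2-\Omega_x^3\Omega_y^3.$$
By (2.1), both quantities in (1.2) are then at most $C((\mathbb E\Psi)^{1/2}+S^{-1})$. We choose $T$ large according to $\varepsilon$, then $\beta_0$ large and $c_0$ small. Since $S\ge(\beta_0/c_0)^2$, this proves (1.2). □

## 7. Proof of Theorem 1.3.

It suffices to write the energy as a sum of local terms satisfying (1.1).

**Lemma 7.1.** *Let $F$ be a real even trigonometric polynomial, positive outside $0$, with $F(0)=0$ and $F''(0)>0$. For some $\rho$, there is a real quadratic form $\mathbf q$ on $\mathbb R^Q$, bounded above and below by positive multiples of $\sum_{e\subset Q}({\rm d}f(e))^2$, such that for all $L>4\rho$ and all real $f$ on $\Lambda$:*
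$$\sum_kF(k)|\widehat f(k)|^2=\sum_{x\in\Lambda}\mathbf q\big(f(x+\cdot)\big).$$
*The Fourier transform is here unitary.*

*Proof.* Set $g(k)=(e^{ik_j}-1)_{j\le d}$. We may write $F=\sum_zc_z|e^{ik\cdot z}-1|^2$ with real $c_z$. Expanding each $e^{ik\cdot z}-1$ along a lattice path gives $F=g^*Ag$, where $A$ is a Hermitian matrix of trigonometric polynomials and $A(0)=F''(0)/2>0$.

The nonnegative matrix $|g|^2{\rm Id}-gg^*$ has kernel $\mathbb Cg$ for $k\ne0$, and $A$ is positive on this kernel. Adding a large multiple of it to $A$ does not change $g^*Ag$. By compactness, we may therefore assume $A\ge2\epsilon>0$ everywhere.

A strictly positive matrix trigonometric polynomial is a finite sum $\sum M_i^*M_i$, where the $M_i$ are matrix trigonometric polynomials [DR]. We apply this to $A-\epsilon$. Each $M_i$ acts on ${\rm d}f$ as a convolution of finite range, and contributes a sum of translates of a nonnegative local form. We choose $Q$ large enough to contain a translate of each of these forms. The remaining term $\epsilon\sum_e({\rm d}f(e))^2$ is shared equally among the cubes. □

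*Proof of Theorem 1.3.* Take $F(k)=\frac12(\widehat J(k+\boldsymbol\pi)-\widehat J(\boldsymbol\pi))$, and let $(q_{yz})$ be the symmetric matrix of $\mathbf q$. Set $f_y=e^{i\boldsymbol\pi\cdot y}(\mathbf S_y/S-t_0e_3)$. Since $\mathbf S_y^2$ is a scalar, the definition of $t_0$ gives:
$$H=\sum_{x\in\Lambda}\sum_{y,z\in Q}q_{yz}\,f_{x+y}\cdot f_{x+z}+{\rm const}.$$
Rotate the spins at the odd sites by the angle $\pi$ about the third axis. Then $f_y$ becomes:
$$\big(S^1_y/S,\ S^2_y/S,\ e^{i\boldsymbol\pi\cdot y}(S^3_y/S-t_0)\big).$$
The local terms are now translates of a single polynomial $P$. They are real symmetric matrices commuting with $\sum_y S^3_y$.

The corresponding function $h$ is $O(2)$-invariant. With $\Omega_y=(\Omega_y^\perp,t_y)$, it is comparable to
$$\sum\big(|\Omega_y^\perp-\Omega_z^\perp|^2+(t_y+t_z-2t_0)^2\big),$$
where the sum is over the edges $\{y,z\}$ of $Q$. We have $|t_y^2-t_z^2|\le2|\Omega_y^\perp-\Omega_z^\perp|$, and:
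$$2t_0(t_y-t_z)=(t_y^2-t_z^2)-(t_y-t_z)(t_y+t_z-2t_0).$$
Therefore:
$$|t_0|\,|t_y-t_z|\le|\Omega_y^\perp-\Omega_z^\perp|+|t_y+t_z-2t_0|.$$
Since $t_0\ne0$, this proves (1.1), and $P$ is admissible. We apply Theorem 1.2 and rotate the odd spins back, which gives (1.4). □
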